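# Kac's walk has cutoff at the dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Kac's walk on SO(n) has total variation cutoff at time n(n−1)/2, with a window of size O(n^{19/10} log^{6/5} n). More generally, the walk formed by its first p columns has cutoff at the dimension of the Stiefel manifold St(n,p) whenever p/log¹² n → ∞. Both statements remain true conditionally on the sequence of rotation planes.

## 1. Introduction

Let $N=\binom n2$. For a pair $e=\{i<j\}$, let $E_e$ be the skew-symmetric matrix with entry $1$ at $(i,j)$, entry $-1$ at $(j,i)$, and zeros elsewhere. Kac's walk on
$$\mathrm{St}(n,p)=\{X\in\mathbb R^{n\times p}:X^\top X=I\},\qquad 1\le p\le n-1,$$
is the Markov chain
$$X_t=\exp(\theta_tE_{e_t})\,X_{t-1},$$
where the planes $e_t$ and the angles $\theta_t\in\mathbb R/2\pi\mathbb Z$ are independent and uniform. Its stationary law is the uniform measure $\mu$, and the state space has dimension
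$$D=np-p(p+1)/2\ \ge\ np/2 .$$
A rotation is determined by its first $n-1$ columns, so $p=n-1$ gives Kac's walk on $\mathrm{SO}(n)$, with $D=N$. Put
$$d(t)=\sup_{X_0}\|\mathrm{Law}(X_t)-\mu\|_{\rm TV},\qquad t_{\rm mix}(\delta)=\min\{t:d(t)\le\delta\}.$$

### Previous results

For $\mathrm{SO}(n)$, Jiang [10] gave the first polynomial bound on $t_{\rm mix}$. Pillai and Smith improved it to $O(n^4\log n)$ [16] and then to $O(n^2\log n)$ [17]. The best result we know is in Jiang's September 2026 preprint [11]:
$$N\le t_{\rm mix}(\delta)\le 26600\,N\qquad\text{for fixed $\delta$ and large $n$}.$$
That paper explicitly leaves open both the leading constant and the existence of cutoff. An $O(n^2)$ bound was also announced by Liu [13], in a preprint that [11] reports as withdrawn.

For general $p$, Pillai, Smith and Vaikuntanathan [18] proved mixing in $O(n(p+\log n)\log n)$ steps in Wasserstein distance, resolving a conjecture of Oliveira [15]. Chen, Qin, Song, Yao and Zhao [4] prove total variation bounds for a parallel complex variant. They remark that their method should give the bound of [18] in total variation for the present walk. For $p=1$, Jain and Mizgerd [9] proved cutoff from a coordinate vector, at a time of order $n\log n$. Cutoff is also known for a different, conjugation-invariant walk that uses uniformly random planes [8].

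### New results

**Theorem 1.** We have $d(t)=1$ for $t<D$. There is an absolute constant $C_0$ such that, if $\varepsilon,\delta\in(0,\frac12]$ and
$$p\ \ge\ C_0\,\varepsilon^{-10}\log^{12}(n/\delta),\tag{1}$$
then for every $X_0$ and every $t\ge(1+\varepsilon)D$,
$$\mathbb E\,\big\|\mathrm{Law}(X_t\mid e_1,\dots,e_t)-\mu\big\|_{\rm TV}\le\delta .\tag{2}$$
In particular, $d(t)\le\delta$.

Taking the smallest $\varepsilon$ allowed by (1) gives the following.

**Corollary 2.**

(a) On $\mathrm{SO}(n)$, for large $n$ and all $\delta\in[1/n,1)$,
$$\binom n2\le t_{\rm mix}(\delta)\le\binom n2+Cn^{19/10}\log^{6/5}n .$$

(b) On $\mathrm{St}(n,p)$, if $p/\log^{12}n\to\infty$, then $t_{\rm mix}(\delta)=(1+o(1))D$ for every fixed $\delta\in(0,1)$.

We do not claim that the exponents are optimal.

The lower bound in Theorem 1 is classical. For $t<D$, the law of $X_t$ is carried by finitely many smooth images of a $t$-dimensional torus, and these are $\mu$-null. The rest of the paper proves (2).

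### Method

Our setup resembles an idea that Cheung, Wang, Yue and So [5] use for nonsmooth optimization on $\mathrm{St}(n,p)$. They average their random block updates into an *averaging operator* $\mathcal A_X$ and work in the metric defined by $\mathcal A_X^{-1}$. In that metric a random block update is an unbiased estimate of a full step. They then bound separately the error caused by the motion of the geometry.

For Kac's walk the analogous operator is $\mathcal A_X=N^{-1}\sum_e(E_eX)\otimes(E_eX)$. In its inverse metric, changing one angle gives an unbiased estimate of any prescribed displacement of the endpoint. The error is a centered random operator $Q$ with $\mathbb EQ^2\approx D\cdot I$.

We correct this error repeatedly, each time averaging over all unused parts of a time interval of length $T$. Each correction multiplies the error by about $\sqrt{D/T}$, which is why the threshold is $D$. Changing an angle also moves all later frames. This produces a divergence term, which we cancel in the same iteration. Integration by parts in the angles then gives (2).

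Several ingredients have precedents.

- Differentiating the endpoint in the angles is central to [11, 13, 16, 17], and localized integration by parts appears in [11, 13].
- Controls that leave a small residual were used by Hairer and Mattingly [7].
- Products over distinct samples are used for bias correction in statistics [12, 19].
- Lemma 4 is a version of the passage from a spectral gap to an approximate design [2]; see also [18].

## 2. Preliminaries

Throughout, $C$ denotes an absolute constant that does not depend on $C_0$ and may change from line to line. By (1), $n$ is large when $C_0$ is large.

### Notation

Let $G=\mathrm{SO}(n)$ and $\mathfrak g=\mathfrak{so}(n)$, with inner product $\langle a,b\rangle=\frac12\operatorname{tr}(a^\top b)$. The $E_e$ form an orthonormal basis. We write $|\cdot|$ for Euclidean norms, including the Hilbert–Schmidt norm of operators on $\mathfrak g$. The operator $\operatorname{ad}a=[a,\cdot\,]$ is skew-adjoint, and $\|\operatorname{ad}E_e\|_{\rm op}=1$. For smooth $\varphi$ on $G$, define $\nabla\varphi(g)\in\mathfrak g$ by
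$$\langle\nabla\varphi(g),a\rangle=\tfrac{d}{ds}\big|_{s=0}\varphi(ge^{sa}).$$

Let $\mathfrak m=\operatorname{span}\{E_{\{i<j\}}:i\le p\}$, which has dimension $D$, and let $\Pi$ be the orthogonal projection onto $\mathfrak m$. If $\varphi$ depends only on the first $p$ columns, then $\nabla\varphi\in\mathfrak m$. If $X$ consists of the first $p$ columns of $g$, then $a\in\mathfrak m$ represents the tangent vector given by the first $p$ columns of $ga$. By (3) below, the squared $\mathcal A_X^{-1}$-norm of that vector is $N|a|^2$.

Lift the walk to $G$ by $g_t=\exp(\theta_tE_{e_t})g_{t-1}$, where $g_0\in G$ is arbitrary. Put
$$v_t=g_{t-1}^{-1}E_{e_t}g_{t-1},\qquad q(v)=N\,v\otimes v-I\in\operatorname{End}(\mathfrak g).$$
Given the past, $v_t$ is uniform on an orthonormal basis of $\mathfrak g$. Hence
$$\mathbb E[q(v_t)\mid\text{the first $t-1$ steps}]=0.\tag{3}$$
Write $\partial_t=\partial/\partial\theta_t$. For $s\ge t$ we have $\partial_tg_s=g_sv_t$. It follows that
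$$\partial_tv_s=\mathbf 1_{s>t}[v_s,v_t],\qquad \partial_tq(v_s)=\mathbf 1_{s>t}[q(v_s),\operatorname{ad}v_t].\tag{4}$$

### Quoted results

**(F1) Spectral gap** [3, 14]. The transition operator of Kac's walk on $L^2(G)$ has spectral gap $\frac{n+2}{2n(n-1)}\ge\frac1{2n}$. It is positive semidefinite, being an average of orthogonal projections.

**(F2) The Casimir operator.** In a finite-dimensional orthogonal representation $\pi$ of $G$, let $\Omega=-\sum_ed\pi(E_e)^2$. Its kernel consists of the invariant vectors. Its other eigenvalues have the form $\sum_i\lambda_i(\lambda_i+n-2i)$ for a nonzero highest weight $\lambda$, so they are at least $n-1$. On $\mathfrak g$ it equals $2(n-2)I$. In particular, $|\operatorname{ad}a|^2=2(n-2)|a|^2$, and Haar measure satisfies $\operatorname{Var}\varphi\le\mathbb E|\nabla\varphi|^2/(n-1)$.

**(F3) Norms of Gaussian matrices** (Bandeira, Boedihardjo and van Handel [1]). Let $Y$ be a real symmetric $D\times D$ matrix with centered, jointly Gaussian entries. Put $\sigma^2=\|\mathbb EY^2\|_{\rm op}$ and $w^2=\sup_{|Z|=1}\mathbb E(\operatorname{tr}YZ)^2$. Then
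$$\mathbb E\|Y\|_{\rm op}\le2\sigma+C\sqrt{\sigma w}\,(\log D)^{3/4}.$$

**(F4) Gaussian concentration and hypercontractivity.** A $\kappa$-Lipschitz function $f$ of a standard Gaussian vector satisfies $\mathbb Ee^{\lambda(f-\mathbb Ef)}\le e^{\lambda^2\kappa^2/2}$. A polynomial $f$ of degree at most $K$ in Gaussian variables satisfies $\|f\|_{L^m}\le(m-1)^{K/2}\|f\|_{L^2}$ for $m\ge2$ [6]. By Minkowski's inequality, the latter also holds for polynomials with values in a Euclidean space.

### One random direction

**Lemma 3.** Let $v=g^{-1}E_{\{1,2\}}g$ with $g$ Haar distributed. Then $\mathbb Eq(v)=0$. For all $Z\in\operatorname{End}(\mathfrak g)$ and $a\in\mathfrak g$,
$$\mathbb E(\operatorname{tr}q(v)Z)^2\le2n|Z|^2,\qquad \mathbb E|\Pi q(v)a|^2\le D(1+6/\sqrt p)\,|a|^2 .$$

*Proof.* All the $E_e$ are conjugate, so the mean vanishes as in (3).

For the first bound we may take $Z$ symmetric. As a function of $g$, the quantity $\operatorname{tr}q(v)Z$ has derivative $2N\langle[v,a],Zv\rangle$ in direction $a$. Its gradient therefore has norm at most $2N|Zv|$. Since $\mathbb E|Zv|^2=|Z|^2/N$, (F2) bounds its variance by $4N|Z|^2/(n-1)=2n|Z|^2$.

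For the second bound, let $x,y$ be independent standard Gaussian vectors in $\mathbb R^n$. By Gram–Schmidt, $xy^\top-yx^\top$ has the law of $\varrho v$, where $\varrho$ is independent of $v$ and $\mathbb E\varrho^2=2N$. Also
$$\mathbb E\langle xy^\top-yx^\top,a\rangle^4=\mathbb E(x^\top ay)^4\le9(\operatorname{tr}a^\top a)^2=36|a|^4.$$
Hence $N^2\,\mathbb E\langle v,a\rangle^4\le9|a|^4$.

The vector $\Pi q(v)a$ is the centered version of $N\langle v,a\rangle\Pi v$, and $N|\Pi v|^2=D+\operatorname{tr}q(v)\Pi$. By Cauchy–Schwarz and the first bound,
$$\mathbb E|\Pi q(v)a|^2\le\mathbb E\big[(D+\operatorname{tr}q(v)\Pi)\,N\langle v,a\rangle^2\big]\le(D+3\sqrt{2nD})\,|a|^2.$$
Finally, $2n/D\le4/p$. ∎

## 3. Blocks and a Gaussian model

### Parameters

Let $\Lambda=\log(n/\delta)$ and set
$$k=\lceil\Lambda/\varepsilon\rceil,\qquad R=\lceil30\Lambda\rceil,\qquad K=R(k+2),\qquad M=\lceil K/\varepsilon\rceil,\qquad B=M+2R,$$
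$$\ell=\lceil e^{10\varepsilon}D/M\rceil,\qquad L=\lceil40Kn\log n\rceil,\qquad T=B(L+\ell),\qquad\tau=\sqrt{n/\ell}.$$
Then $k\le C\Lambda/\varepsilon$, $K\le C\Lambda^2/\varepsilon$, $M\le C\Lambda^2/\varepsilon^2$ and $\tau\le\sqrt{2M/p}$. By (1), each of
$$kKM\tau\le\frac{C\Lambda^6}{\varepsilon^5\sqrt p},\qquad\frac{Kk^2}{\varepsilon^2p}\le\frac{C\Lambda^4}{\varepsilon^5p},\qquad\frac L{\varepsilon\ell}\le\frac{C\Lambda^5}{\varepsilon^4p},\qquad\frac{(\log n)^{3/4}}{\varepsilon p^{1/4}}\tag{5}$$
can be made smaller than any given absolute constant by taking $C_0$ large. Likewise $K$, $B$ and $k\sqrt M$ are at most $n$, and $M\le\varepsilon D$. Since $2R\le K\le\varepsilon M$,
$$T\le(1+\varepsilon)^2M\ell\le e^{13\varepsilon}D.$$

Given the planes, every step preserves $\mu$, so the left side of (2) is nonincreasing in $t$. **It therefore suffices to prove (2) at time $T$.** Theorem 1 then follows by replacing $\varepsilon$ with $\varepsilon/26$ and enlarging $C_0$.

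Divide $\{1,\dots,T\}$ into $B$ consecutive *blocks*. Each block consists of $L$ *idle* steps followed by $\ell$ *active* steps. All of these are ordinary steps of the walk, but we will differentiate only in the active angles. Define
$$\mathbf q_b=\frac1\ell\sum_{t\text{ active in block }b}q(v_t),\qquad \mathbf q=(\mathbf q_1,\dots,\mathbf q_B).$$

### Polynomials

Let $\mathcal W\subset\operatorname{End}(\mathfrak g)$ be the linear span of the operators $q(v)$ with $v$ conjugate to $E_{\{1,2\}}$. A *block polynomial* is a map $\Phi$ from $\mathcal W^B$ to a Euclidean space that is affine in each of its variables $q_1,\dots,q_B$. It has a unique expansion
$$\Phi=\sum_{A\subset\{1,\dots,B\}}\Phi_A,$$
where $\Phi_A$ is a multilinear function of $(q_b)_{b\in A}$. Its *degree* is the largest $|A|$ with $\Phi_A\ne0$. It is *free of $b$* if it does not depend on $q_b$.

Let $\gamma_1,\dots,\gamma_B$ be independent centered Gaussian elements of $\mathcal W$, each with covariance $\ell^{-1}\operatorname{Cov}q(v)$, where $v$ is as in Lemma 3. This covariance is nondegenerate on $\mathcal W$ and invariant under conjugation by $\operatorname{Ad}(G)$. Define
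$$\|\Phi\|^2=\mathbb E|\Phi(\gamma)|^2=\sum_A\|\Phi_A\|^2.$$

**Lemma 4.** If $\Phi$ has degree at most $K$, then $\mathbb E|\Phi(\mathbf q)|^2\le2\|\Phi\|^2$ for every $g_0$.

*Proof.* Let $\mathcal V$ be the space of functions on $G$ that are polynomials of degree at most $8K$ in the matrix entries. It is translation invariant and has dimension $m\le(n^2+1)^{8K}\le n^{17K}$. By invariance, the squares of an orthonormal basis of $\mathcal V$ sum to the constant $m$. So every $\psi\in\mathcal V$ satisfies $\|\psi\|_{L^\infty}\le\sqrt m\|\psi\|_{L^2}$, and consequently $\|\psi\|_{L^2}\le\sqrt m\|\psi\|_{L^1}$.

Let $W$ be a product of $L$ independent Kac rotations. The transition operator preserves $\mathcal V$. By (F1), every nonnegative $\psi\in\mathcal V$ satisfies
$$\mathbb E\psi(W)\le\int\psi+\sqrt m\,e^{-L/(2n)}\|\psi\|_{L^2}\le(1+n^{-3})\int\psi,$$
where the integrals are with respect to Haar measure.

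Fix everything except the product of the idle rotations in one block. As a function of that product, $|\Phi(\mathbf q)|^2$ is a nonnegative element of $\mathcal V$, because each $q(v_t)$ has degree at most four in it. We may therefore replace the $B$ idle products, one at a time, by independent Haar matrices. The total cost is a factor $(1+n^{-3})^B\le2$.

After this replacement, the states at the starts of the active stretches are independent Haar matrices, independent of all active steps. The $\mathbf q_b$ are therefore independent. Each $v_t$ now has the law in Lemma 3, and the $q(v_t)$ are martingale differences by (3). So $\mathbf q_b$ has the same mean and covariance as $\gamma_b$. For independent arguments, these moments determine the second moment of a block polynomial. ∎

### Derivatives

For $0\le b\le B$, let $G$ act on block polynomials by substituting $\operatorname{Ad}(g)^{-1}q_c\operatorname{Ad}(g)$ for $q_c$, for every $c>b$. This action preserves $\|\cdot\|$. Let $\mathcal L^b_a$ be its derivative in direction $a\in\mathfrak g$. Thus
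$$\mathcal L^b_aq_c=\mathbf 1_{c>b}[q_c,\operatorname{ad}a],$$
and $\mathcal L_a^b$ acts separately on each component $\Phi_A$.

Let $\nabla^b\Phi$ be the linear map $a\mapsto\mathcal L^b_a\Phi$. If $\Phi$ is scalar, we regard $\nabla^b\Phi$ as $\mathfrak g$-valued. If $\xi$ is $\mathfrak g$-valued, then $\nabla^b\xi$ is $\operatorname{End}(\mathfrak g)$-valued, and we put $\operatorname{div}^b\xi=\operatorname{tr}\nabla^b\xi$.

If $\Phi$ has degree at most $K$, then
$$\|\nabla^b\Phi\|\le3K\sqrt n\,\|\Phi\|.\tag{6}$$
Indeed, $\|\nabla^b\Phi\|^2=\langle\Phi,\Omega\Phi\rangle$ for the Casimir operator of this action. Since $\mathcal W\subset\mathfrak g\otimes\mathfrak g$, every irreducible constituent occurs in some $\mathfrak g^{\otimes j}$ with $j\le2K$. On that space, the Leibniz rule, the triangle inequality and (F2) bound $\Omega$ by $2(n-2)j^2\le8K^2n$.

### Changing the angles in one block

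For a $\mathfrak g$-valued block polynomial $\xi$ that is free of $b$, define the pair of block polynomials
$$\mathcal N_b\xi=\Big(\Pi(I+q_b)\xi,\ \ \operatorname{div}^b\xi+\operatorname{tr}(q_b\nabla^b\xi)\Big).$$
For $t$ active in block $b$, put $u_t=(N/\ell)\langle v_t,\xi(\mathbf q)\rangle$. By (4), we have $\partial_tv_t=0$ and $\partial_t[\xi(\mathbf q)]=(\nabla^b\xi)(\mathbf q)\,v_t$. Summing over these $t$ gives
$$\Big(\sum_tu_t\,\Pi v_t,\ \sum_t\partial_tu_t\Big)=(\mathcal N_b\xi)(\mathbf q).\tag{7}$$
The two components are the endpoint displacement and the divergence of the vector field $\sum_tu_t\partial_t$.

## 4. Two estimates

Write $Q_b=\Pi q_b\Pi$.

**Lemma 5.** Let $\xi$ be $\mathfrak g$-valued, free of $c$, and of degree less than $K$. For every $b$:

1. $\|\Pi q_c\xi\|\le C\sqrt M\,\|\xi\|$.
2. $\|\operatorname{tr}(q_c\nabla^b\xi)\|\le CK\tau\sqrt n\,\|\xi\|$.
3. If $\xi$ is $\mathfrak m$-valued, then $\|\operatorname{div}^b(Q_c\xi)\|\le CK\tau\sqrt n\,\|\xi\|$.

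*Proof.* Condition on all the Gaussian variables except $\gamma_c$, and apply Lemma 3. Since $D/\ell\le M$, this gives part 1. It also gives
$$\|\operatorname{tr}(q_cZ)\|\le\sqrt2\,\tau\|Z\|\tag{8}$$
for every $\operatorname{End}(\mathfrak g)$-valued $Z$ that is free of $c$. Part 2 follows from (8) and (6).

For part 3, the Leibniz rule gives
$$\operatorname{div}^b(Q_c\xi)=\operatorname{tr}(Q_c\nabla^b\xi)+\mathbf 1_{c>b}\sum_{E_e\in\mathfrak m}\big\langle E_e,\ q_c[E_e,\xi]-[E_e,q_c\xi]\big\rangle.$$
Since $\langle E_e,[E_e,z]\rangle=0$ for all $z$, this equals
$$\operatorname{tr}\big(q_c\,\Pi(\nabla^b\xi)\Pi\big)-\mathbf 1_{c>b}\operatorname{tr}\big(q_c(\operatorname{ad}\xi)\Pi\big).$$
Now apply (8), (6) and $|\operatorname{ad}\xi|\le\sqrt{2n}\,|\xi|$. ∎

Call $\mathcal M=\{R+1,\dots,R+M\}$ the set of *main blocks*. For $b\in\mathcal M$ and $\Phi$ of degree at most $K$, define
$$S_b\Phi=\sum_{A\not\ni b}\frac{\Phi_A}{M-|A\cap\mathcal M|}.$$
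This shares each component equally among the main blocks it does not use. The polynomial $S_b\Phi$ is free of $b$, and $S_b$ commutes with every $\mathcal L^c_a$. Moreover,
$$\sum_{b\in\mathcal M}S_b\Phi=\Phi,\qquad\|S_b\Phi\|\le\frac2M\|\Phi\|.\tag{9}$$
For $\mathfrak m$-valued $r$, put
$$\mathcal Qr=\sum_{b\in\mathcal M}Q_bS_br.$$
The next lemma is where the sharp threshold enters.

**Lemma 6.** If $0\le j\le k$ and $r$ is $\mathfrak m$-valued of degree at most $K-j$, then
$$\|\mathcal Q^jr\|\le Ce^{-\varepsilon j}\|r\|.$$

*Proof.* Assume $j\ge1$. Split $r$ according to the value of $d=|A\cap\mathcal M|$. The pieces are orthogonal, and so are their images under $\mathcal Q^j$. We may thus assume that only one value of $d$ occurs. Then
$$\mathcal Q^jr=\frac{H}{(M-d)\cdots(M-d-j+1)},\qquad H=\sum_A\ \sum_{\substack{b_1,\dots,b_j\in\mathcal M\setminus A\\ \text{distinct}}}Q_{b_j}\cdots Q_{b_1}r_A .$$

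*Reduction to one Gaussian matrix.* Let $Y=\sum_{b\in\mathcal M}\Pi\gamma_b\Pi$, acting on $\mathfrak m$. Let $P$ be any monic real polynomial of degree $j$. Expanding $P(Y)r(\gamma)$ gives $H(\gamma)$ plus terms that each involve fewer than $d+j$ distinct main blocks.

Each term of $H(\gamma)$ is linear in each of $d+j$ independent centered main variables. Any one of the other terms omits at least one of these variables, so the two terms are orthogonal. Therefore
$$\|\mathcal Q^jr\|\le\big((1-\varepsilon)M\big)^{-j}\,\big\|P(Y)r(\gamma)\big\|_{L^2}.\tag{10}$$

*The norm of $Y$.* Put $s=\sqrt{MD/\ell}$, so that $s\le e^{-5\varepsilon}M$. By Lemma 3, the parameters in (F3) satisfy
$$\sigma^2\le s^2(1+6/\sqrt p),\qquad w^2\le2nM/\ell\le4s^2/p.$$
By (F3) and (5),
$$\mathbb E\|Y\|_{\rm op}\le y_0:=2s(1+\varepsilon).$$
As a function of the underlying standard Gaussian vector, $\|Y\|_{\rm op}$ is $w$-Lipschitz, and $w/y_0\le p^{-1/2}$. So by (F4), the variable $x=(\|Y\|_{\rm op}/y_0-1)_+$ satisfies
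$$\mathbb Ee^{\lambda x}\le2e^{\lambda^2/(2p)}\qquad(\lambda\ge0).\tag{11}$$

*The choice of $P$.* Take $P(y)=2(y_0/2)^j\,\mathsf T_j(y/y_0)$, where $\mathsf T_j$ is the Chebyshev polynomial of the first kind. This $P$ is monic. We have $|\mathsf T_j|\le1$ on $[-1,1]$, $\mathsf T_j(\cosh z)=\cosh jz$, and $\cosh\sqrt{2x}\ge1+x$. Hence
$$\|P(Y)\|_{\rm op}\le2(y_0/2)^je^{j\sqrt{2x}}\le2(y_0/2)^je^{\varepsilon j}e^{jx/(2\varepsilon)}.$$
By (11) and (5),
$$\|e^{jx/(2\varepsilon)}\|_{L^{2K+2}}\le2\exp\Big(\frac{(2K+2)k^2}{8\varepsilon^2p}\Big)\le C.$$
By (F4), $\|r(\gamma)\|_{L^{2+2/K}}\le(1+2/K)^{K/2}\|r\|\le e\|r\|$. Hölder's inequality and (10) now give
$$\|\mathcal Q^jr\|\le C\Big(\frac{s(1+\varepsilon)e^\varepsilon}{(1-\varepsilon)M}\Big)^j\|r\|\le Ce^{-\varepsilon j}\|r\|.$$
The last step uses $(1-\varepsilon)^{-1}\le e^{2\varepsilon}$. ∎

## 5. An almost exact, almost divergence-free control

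**Proposition 7.** Let $a=E_e\in\mathfrak m$. There are $\mathfrak g$-valued block polynomials $\xi_1,\dots,\xi_B$ of degree less than $K$, with $\xi_b$ free of $b$ and $\sum_b\|\xi_b\|\le Cn$, such that the residual
$$(r,h)=(a,0)-\sum_b\mathcal N_b\xi_b$$
satisfies
$$\mathcal E(r,h):=\|r\|+\sqrt{M/n}\,\|h\|\le2^{-R}.$$

*Proof.* Start from $(r,h)=(a,0)$, for which $\mathcal E=1$. We perform $R$ rounds. Each round subtracts terms of the form $\mathcal N_b\xi$ and reduces $\mathcal E$ by at least half. At the end, $\xi_b$ is the sum of all the polynomials used with block $b$.

**A symmetry.** Choose a diagonal matrix $J\in G$ with exactly two entries equal to $-1$, one indexed by an element of $e$ and one not. Then $O=\operatorname{Ad}(J)$ is an orthogonal involution and a Lie algebra automorphism. It commutes with $\Pi$, and $Oa=-a$.

Call a scalar block polynomial $h$ *odd* if $h(OqO)=-h(q)$, where all $B$ variables are conjugated. Call a $\mathfrak g$-valued one $\xi$ *odd* if $O\xi(OqO)=-\xi(q)$. The initial pair is odd.

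Let $\Omega=-\sum_{e'}(\mathcal L^0_{E_{e'}})^2$. An odd scalar polynomial is orthogonal to all $G$-invariant ones. By (F2), $\Omega^{-1}$ is therefore defined on odd scalar polynomials and has norm at most $1/(n-1)$ there. It acts separately on each component $h_A$.

By the listed properties of $O$, oddness is preserved by $\Pi$, multiplication by $q_b$, $S_b$, $\mathcal N_b$, $\Omega^{-1}$, and the gradient $\nabla^0$ of scalars. So every residual below is odd.

**Round $i$.** Put $\alpha=R+1-i$ and $\omega=R+M+i$. Inductively, the current pair $(r,h)$ has degree at most $(i-1)(k+2)$ and depends only on blocks strictly between $\alpha$ and $\omega$. The three steps below use only $\alpha$, $\omega$ and the main blocks, and they raise the degree by at most $k+2$. So the induction continues and all degrees stay at most $K$. Write $\mathcal E=\mathcal E(r,h)$.

*Step 1: cancel the divergence using the early block $\alpha$.* Put $\xi=-\nabla^0\Omega^{-1}h$. It depends only on blocks strictly between $\alpha$ and $\omega$. Thus
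$$\operatorname{div}^\alpha\xi=\operatorname{div}^0\xi=h,\qquad\|\xi\|^2=\langle h,\Omega^{-1}h\rangle\le\frac{\|h\|^2}{n-1}.$$
Subtracting $\mathcal N_\alpha\xi$ leaves
$$r'=r-\Pi(I+q_\alpha)\xi,\qquad h'=-\operatorname{tr}(q_\alpha\nabla^\alpha\xi).$$
By parts 1 and 2 of Lemma 5,
$$\|r'\|\le C\mathcal E,\qquad\|h'\|\le CK\tau\|h\|.\tag{12}$$

*Step 2: center the displacement error using the late block $\omega$.* The polynomial $r'$ depends only on blocks before $\omega$, so $\nabla^\omega r'=0$. Subtracting $\mathcal N_\omega r'$ leaves $(r_0,h')$, where
$$r_0=-Q_\omega r',\qquad \|r_0\|\le C\sqrt M\,\mathcal E.$$

*Step 3: shrink the displacement error using the main blocks.* Put $r_j=(-\mathcal Q)^jr_0$. For $j=0,\dots,k-1$ in turn, subtract $\sum_{b\in\mathcal M}\mathcal N_b(S_br_j)$. By (9), this replaces the first component $r_j$ by $r_{j+1}$. The round ends with the pair
$$r^+=r_k,\qquad h^+=h'-\sum_{j=0}^{k-1}\sum_{b\in\mathcal M}\Big(S_b\operatorname{div}^br_j+\operatorname{tr}(q_b\nabla^bS_br_j)\Big).$$

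**The size of the new residual.** By Lemma 6,
$$\|r_j\|\le C\sqrt M\,e^{-\varepsilon j}\,\mathcal E\qquad(0\le j\le k).\tag{13}$$
Each $r_j$ has the form $\sum_cQ_c\zeta_c$, where $\zeta_c$ is $\mathfrak m$-valued and free of $c$, and $\sum_c\|\zeta_c\|\le C\sqrt M\,\mathcal E$. For $j=0$, take the single term $\zeta_\omega=-r'$. For $j\ge1$, take $\zeta_c=-S_cr_{j-1}$ for $c\in\mathcal M$, and use (9) and (13).

Part 3 of Lemma 5 therefore gives
$$\|\operatorname{div}^br_j\|\le CK\tau\sqrt{nM}\,\mathcal E\qquad\text{for all }b.$$
Combining this with (9), (12), (13) and part 2 of Lemma 5, we obtain
$$\|h^+\|\le CK\tau\|h\|+CkK\tau\sqrt{nM}\,\mathcal E.$$
Since $e^{-\varepsilon k}\le1/n$ and $M\le n$,
$$\mathcal E(r^+,h^+)\le C\big(n^{-1/2}+kKM\tau\big)\mathcal E\le\tfrac12\mathcal E$$
by (5), once $C_0$ is large enough.

Finally, the norms of the polynomials to which some $\mathcal N_b$ is applied in this round sum to at most $Ck\sqrt M\,\mathcal E\le Cn\,\mathcal E$. Summing over the rounds gives $\sum_b\|\xi_b\|\le Cn$. ∎

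## 6. Proof of Theorem 1

In this section $\|\cdot\|_2$ is the $L^2$ norm for the actual walk. All bounds are uniform in $g_0$.

**The control.** For each basis vector $a=E_e\in\mathfrak m$, take $\xi^a_b,r^a,h^a$ from Proposition 7. For $t$ active in block $b$, define
$$u_t=\frac N\ell\sum_a\langle v_t,\xi_b^a(\mathbf q)\rangle\,a\ \in\mathfrak m,$$
and put $u_t=0$ for idle $t$. Define $U\in\operatorname{End}(\mathfrak m)$ and $\eta\in\mathfrak m$ by
$$Uz=\sum_a\langle r^a(\mathbf q),z\rangle\,a,\qquad\eta=\sum_ah^a(\mathbf q)\,a.$$
By (7), for all $z\in\mathfrak m$,
$$\sum_tu_t\langle v_t,z\rangle=(I-U)z,\qquad\sum_t\partial_tu_t=-\eta.\tag{14}$$
Proposition 7 and Lemma 4 give
$$\|U\|_2\le n2^{-R},\qquad\|\eta\|_2\le n^22^{-R},\qquad\|u_t\|_2\le Cn^4.\tag{15}$$

We also need two bounds on derivatives of $U$. First, $U$ is a trigonometric polynomial of degree at most $4K$ in each angle. By Parseval's identity,
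$$\|\partial_tU\|_2\le4K\|U\|_2\le4n^22^{-R}.\tag{16}$$

Second, for a unit vector $z\in\mathfrak g$, let $\partial_z$ denote differentiation at $s=0$ when $g_0$ is replaced by $g_0e^{sz}$, with the planes and angles fixed. This replacement sends every $g_t$ to $g_te^{sz}$. Hence $\partial_z[\Phi(\mathbf q)]=(\mathcal L^0_z\Phi)(\mathbf q)$ for every block polynomial $\Phi$. By (6) and Lemma 4,
$$\|\partial_zU\|_2\le Cn^32^{-R}.\tag{17}$$

**Localization.** Fix a smooth $\psi:[0,\infty)\to[0,1]$ that equals $1$ on $[0,\frac1{16}]$ and $0$ on $[\frac14,\infty)$. Put
$$\chi=\psi(|U|^2),\qquad V=\chi\,(I-U)^{-1},$$
with $V=0$ when $|U|\ge\frac12$. Both are smooth functions of $U$. We have $\|V\|_{\rm op}\le2$, and every first derivative satisfies
$$|\partial\chi|+\|\partial V\|_{\rm op}\le C|\partial U|.$$
By Markov's inequality and (15),
$$\mathbb P(\chi\ne1)\le16n^24^{-R}.\tag{18}$$

**Integration by parts.** For each sequence of planes $\mathbf e=(e_1,\dots,e_T)$, choose a smooth function $f_{\mathbf e}:\mathrm{St}(n,p)\to[-1,1]$. Let $\varphi_{\mathbf e}$ be its lift to $G$, and put $F=\varphi_{\mathbf e}(g_T)$. Then
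$$\nabla\varphi_{\mathbf e}\in\mathfrak m,\qquad \partial_tF=\langle v_t,\nabla\varphi_{\mathbf e}(g_T)\rangle.$$
So (14) gives $\chi\nabla\varphi_{\mathbf e}(g_T)=\sum_tVu_t\,\partial_tF$. Given $\mathbf e$, the angles are uniform on a torus. Integrating by parts there,
$$\mathbb E[\chi\nabla\varphi_{\mathbf e}(g_T)]=\mathbb E\Big[F\Big(V\eta-\sum_t(\partial_tV)u_t\Big)\Big].$$
By Cauchy–Schwarz, (15), (16) and $T\le Cn^2$, this vector has norm at most $Cn^82^{-R}$.

**Conclusion.** Regard $\Psi(g_0)=\mathbb E[\chi F]$ as a smooth function of the starting point. For a unit vector $z\in\mathfrak g$,
$$\partial_z\Psi=\big\langle\mathbb E[\chi\nabla\varphi_{\mathbf e}(g_T)],z\big\rangle+\mathbb E[F\,\partial_z\chi].$$
The preceding bound and (17) give $|\nabla\Psi|\le Cn^82^{-R}$ everywhere on $G$. The diameter of $G$ is at most $\pi\sqrt n$. Together with (18), this shows that for all $g_0,g_0'\in G$,
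$$|\mathbb E_{g_0}F-\mathbb E_{g_0'}F|\le Cn^92^{-R}\le Cn^9(\delta/n)^{20}\le\delta.$$

Now average $g_0'$ over Haar measure. From a Haar start, $X_T$ has law $\mu$ given $\mathbf e$. Hence, for every $X_0$,
$$\Big|\,\mathbb E\Big[f_{\mathbf e}(X_T)-\int f_{\mathbf e}\,d\mu\Big]\Big|\le\delta.$$
There are finitely many sequences $\mathbf e$, and smooth test functions determine total variation on a compact manifold. Taking the supremum over each $f_{\mathbf e}$ separately proves (2) at time $T$. By the reduction in Section 3, this proves Theorem 1. ∎
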